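# The exponential profile of eigenvectors of multidimensional Toeplitz matrices with a random potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the eigenvectors of a non-Hermitian finite range Toeplitz matrix on a large convex subset of $\mathbb Z^d$, $d\ge2$, perturbed by a random potential. For polynomially small disorder we prove that, with high probability, every eigenvector $v$ whose eigenvalue $\lambda$ satisfies a nondegeneracy condition obeys
$$\log|v(x)/v(y)|=\mu(\lambda)\cdot(x-y)+O\big(|x-y|^{1-c}+(\log N)^C\big)$$
at all pairs of sites. Here $N$ is the size of the domain and $\mu(\lambda)$ minimizes the Ronkin function of the symbol. This is the profile predicted by Wang, Song and Wang for the non-Hermitian skin effect. A coarser estimate holds without the nondegeneracy condition and at fixed disorder, and shows that the skin effect survives a weak random potential in every dimension. The proofs combine a variational principle for eigenvectors, valid for any irreducible matrix with a random diagonal, with large scale regularity theory.

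## 1. Introduction and statement of results

### 1.1. The setting

The eigenvectors of a non-Hermitian Toeplitz matrix tend to accumulate at the boundary, a phenomenon known in physics as the skin effect [YW]. In one dimension and without noise, their decay rates are given by the moduli of the roots of $p(\zeta)=\lambda$, where $p$ is the symbol [SS, BG]. These matrices are spectrally very unstable, so one must ask what the eigenvectors look like in the presence of disorder.

Basak, Vogel and Zeitouni [BVZ] answered this question in one dimension, for the perturbation $N^{-\gamma}Q$ with $Q$ a full matrix of independent entries and $\gamma>1$. They showed that most eigenvectors localize on the scale $N/\log N$, at the end of the interval selected by a winding number. Their argument uses that $p(\zeta)=\lambda$ has finitely many roots and that the noise couples every pair of sites.

Both features are absent when the lattice has dimension $d\ge2$ and the disorder is a potential. The roots form a complex hypersurface, which offers a continuum of candidate decay rates. A potential also commutes with exponential weights, so it need not remove the exponential growth of the resolvent. Wang, Song and Wang [WSW] predicted that the selected rate is the minimizer of the Ronkin function of $p-\lambda$.

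*We prove this prediction under a weak random potential, as a two-sided estimate for individual eigenvectors that holds at every site and down to polylogarithmic distances.*

### 1.2. The results

Let $d\ge2$ and let $p(\zeta)=\sum_{k\in\mathbb Z^d,\,|k|_\infty\le b}a_k\zeta^{-k}$ be a Laurent polynomial. For $\mathcal O\subset\mathbb R^d$ put $[\mathcal O]=\{\lfloor u\rfloor:u\in\mathcal O\}$, the floor being taken coordinatewise. Fix a nonempty bounded open convex set $\Omega$, and let $\Lambda=[N\Omega]$ and $n=|\Lambda|$. We consider
$$H=P_N+\delta V,\qquad P_N=(a_{x-y})_{x,y\in\Lambda},\qquad V=\operatorname{diag}(V_x)_{x\in\Lambda}.$$

**Assumption 1.1.** $a_{e_j}\ne0$ and $a_{-e_j}\neq0$ for $j=1,\dots,d$.

**Assumption 1.2.** The variables $V_x$, $x\in\mathbb Z^d$, are i.i.d., real or complex, with $\mathbf E|V_x|^2\le1$. There are $\alpha\in(0,1]$ and $C_0$ such that $\mathbf P(|V_x-w|\le\varepsilon)\le C_0\varepsilon^\alpha$ for all $w\in\mathbb C$ and $\varepsilon>0$.

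Both assumptions are in force throughout. With $d\xi$ the normalized Haar measure, the *Ronkin function* is
$$R_z(\nu)=\int_{\mathbb T^d}\log|p(e^{\nu+i\xi})-z|\,d\xi,\qquad z\in\mathbb C,\ \nu\in\mathbb R^d .$$
It is convex in $\nu$ and tends to infinity with $|\nu|$.

**Definition 1.3.** A point $z$ is *regular* if there is $\mu=\mu(z)\in\mathbb R^d$ such that $R$ is jointly $C^3$ near $(z,\mu)$, $\nabla R_z(\mu)=0$, and $\nabla^2R_z(\mu)$ is positive definite.

The regular points form an open set, and on it $\mu(z)$ is the unique minimizer of $R_z$. Our main result is the following.

**Theorem 1.4.** *Let $\delta=N^{-\gamma}$ with any $\gamma>0$, and let $\mathcal Z$ be a compact set of regular points. There are $c,C>0$ such that for large $N$, with probability at least $1-N^{-2}$, every eigenpair $(\lambda,v)$ of $H$ with $\lambda\in\mathcal Z$ satisfies*
$$\Big|\log\frac{|v(x)|}{|v(y)|}-\mu(\lambda)\cdot(x-y)\Big|\le C|x-y|^{1-c}+(\log N)^C\qquad\text{for all }x,y\in\Lambda. \tag{1.1}$$

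The rate $\mu(\lambda)$ does not depend on $\Omega$, on $\gamma$, or on the law of the potential. Some disorder is needed: at $\delta=0$ eigenvectors can vanish at some sites, even for nearest neighbour symbols on a cube.

The second theorem requires no regularity and allows $\delta$ to be independent of $N$. Put
$$\mathcal K_z(\varepsilon)=\{\nu:R_z(\nu)\le\min R_z+\varepsilon\}.$$

**Theorem 1.5.** *Fix $\gamma,A>0$. There are $c,C>0$ such that for large $N$ and any $\delta\in[N^{-\gamma},1]$, with probability at least $1-N^{-2}$, every eigenpair of $H$ with $|\lambda|\le A$ satisfies*
$$\log\frac{|v(x)|}{|v(y)|}\le\max_{\nu\in\mathcal K_\lambda(C\delta^c)}\nu\cdot(x-y)+N^{1-c}\qquad\text{for all }x,y\in\Lambda. \tag{1.2}$$

Exchanging $x$ and $y$ gives a lower bound. So whenever $R_\lambda$ has a unique minimizer, (1.2) determines $N^{-1}\log|v|$ as $N\to\infty$ and $\delta\to0$.

When it exists, $\partial_jR_z(0)$ is the winding number of $\xi_j\mapsto p(e^{i\xi})$ around $z$, averaged over the other angles [WSW, Section III]. The hypothesis in (i) below is thus the $d$-dimensional form of the nonzero winding condition of [BVZ].

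**Corollary 1.6.** *Let $\mathcal Z$ be compact. For large $N$, with probability at least $1-N^{-2}$, the following hold for all $x\in\Lambda$ and all eigenpairs with $\lambda\in\mathcal Z$ and $\|v\|_2=1$.*

*(i) Suppose $R_z(0)>\min R_z$ for all $z\in\mathcal Z$. There is $\delta_0>0$, independent of $N$, such that for $N^{-\gamma}\le\delta\le\delta_0$,*
$$|v(x)|\le\exp\big(-c\operatorname{dist}(x,\partial(N\Omega))+N^{1-c}\big).$$

*(ii) In the setting of Theorem 1.4, suppose that $\Omega$ is a polytope and that for each $z\in\mathcal Z$ the function $u\mapsto\mu(z)\cdot u$ is maximal on $\overline\Omega$ only at the vertex $u_*$. Then*
$$|v(x)|\le\exp\big(-c|x-Nu_*|+(\log N)^C\big).$$

In (ii), all these eigenvectors are localized on the same polylogarithmic set of sites. Finally, we record that Theorem 1.4 covers nearly the whole spectrum for open families of symbols.

**Proposition 1.7.** *Let $p_0$ be one of the following:*

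- *a nearest neighbour symbol for which the numbers $\sqrt{a_{e_j}a_{-e_j}}$ are not all real multiples of one another;*
- *a symbol in $d=2$ with $a_k=a_{-k}$ whose range on the unit torus has nonempty interior.*

*For every $\varepsilon>0$ there is a compact set $\mathcal Z$ with the following property. For all $p$ of range at most $b$ close enough to $p_0$, and $\delta=N^{-\gamma}$, the set $\mathcal Z$ consists of regular points and contains at least $(1-\varepsilon)n$ eigenvalues with probability tending to one.*

### 1.3. Connection to non-Bloch band theory and to earlier methods

The prediction of [WSW] belongs to their amoeba formulation of non-Bloch band theory. The unperturbed problem can depend on the shape of the sample, and the role of weak disorder in removing this dependence is discussed in [Hu, XXH].

For one-dimensional chains, the use of exponential weights in the presence of a random potential goes back to [HN]. See [GK, ABDHL, BH] for mathematical work on chains and [Ba] for a survey of noisy Toeplitz matrices. Random potentials in higher dimensions have been used to prove Weyl laws for eigenvalues [Sj, Be]. We know of no earlier proof of the eigenvector profile for these disordered models in $d\ge2$. The noise in [BVZ] is different from ours, and neither result contains the other.

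Several ingredients of the proof have precedents. Minimizing a determinant over diagonal scalings is the idea behind the capacity of [GS]. The Ronkin function appears as a free energy in the dimer model [KOS]. The iteration over scales follows the large scale regularity method of homogenization [AL, AS], and the blow-up for functionals of linear growth is in the spirit of [AG]. Section 6 uses the truncation method of De Giorgi and Stampacchia. The main new step is that $\log|v|$ almost minimizes a convex functional.

### 1.4. Extensions

We expect that for a generic symbol all but $o(n)$ eigenvalues are regular, but we prove only Proposition 1.7. We have not optimized the exponents in (1.1). It also remains open whether an estimate at all scales holds at fixed $\delta$, with a renormalized rate.

### 1.5. Structure of the paper

Section 2 proves the variational principle, and Section 3 outlines how it is used. Sections 4 and 5 identify the large scale limit of the functional. Section 6 proves Theorem 1.5. Section 7 contains a deterministic decay estimate, from which Section 8 derives Theorem 1.4 and Corollary 1.6. Section 9 proves Proposition 1.7.

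### 1.6. Notation

The constants $c,C>0$ may change from line to line. They depend only on $p,\Omega,\gamma,\alpha,C_0$ and on $A$ or $\mathcal Z$. We always take $|z|\le A$, with $\mathcal Z\subset\{|z|\le A\}$, and $N$ large. The open ball is denoted by $D(u,r)$, and singular values are ordered as $s_1\ge s_2\ge\cdots$.

Two sites are *linked* if $0<|x-y|_\infty\le b$. For a function $\chi$ on $B\subset\mathbb Z^d$, $\|\nabla\chi\|_B$ is the sum of $|\chi(x)-\chi(y)|$ over nearest neighbour pairs in $B$. We identify $\chi$ with the function $u\mapsto\chi(\lfloor u\rfloor)$.

## 2. A variational principle for eigenvectors

For a square matrix $M$, a real function $\chi$ on its index set, and $\eta>0$, define
$$M^\chi(x,y)=e^{\chi(y)-\chi(x)}M(x,y),\qquad \mathcal D_\eta(M)=\tfrac12\log\det(\eta^2+MM^*).$$
The next theorem uses no Toeplitz structure.

**Theorem 2.1.** *Let $P$ be any irreducible $n\times n$ matrix, $n\ge3$, and let $H=P+\delta V$. Almost surely $H$ has simple eigenvalues and its eigenvectors have no zero entry. For $\varepsilon>0$, with probability at least $1-2C_0n^3\varepsilon^\alpha$, every eigenpair $(\lambda,v)$ satisfies, with $\phi=\log|v|$,*
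$$\mathcal D_\eta\big((H-\lambda)^\phi\big)\le\inf_\chi\mathcal D_{\eta'}\big((H-\lambda)^\chi\big)+\log\frac{n\eta}{\eta'},\qquad 0<\eta'\le\eta\le\frac{\delta\varepsilon}{4n^3}. \tag{2.1}$$

*Proof.* 1. We claim that almost surely the eigenvalues are simple and none of them is an eigenvalue of a principal submatrix of order $n-1$. This says that a discriminant and $n$ resultants do not vanish. They are polynomials in the independent atomless variables $V_x$, so it suffices to find one diagonal for which the claim holds.

Consider $\operatorname{diag}(s)+tP$ with distinct $s_x$ and $t\to0$. Let $v$ be the eigenvector close to the $y$-th basis vector, with $v(y)=1$. Let $k$ be the length of a shortest path from $w\ne y$ to $y$ in the directed graph of $P$. Induction in the eigenvalue equation gives
$$v(w)=t^k\sum_{w=w_0\to\dots\to w_k=y}\ \prod_{i<k}\frac{P(w_i,w_{i+1})}{s_y-s_{w_i}}+O(t^{k+1}).$$
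Different shortest paths have different vertex sets, so the sum is nonzero for generic $s$. The same holds for left eigenvectors.

At a simple eigenvalue, $\operatorname{adj}(H-\lambda)=vu^{\mathsf T}$ with $v,u$ right and left eigenvectors, and the diagonal entries of this matrix are the principal minors of order $n-1$. This proves the claim. It also shows that almost surely no eigenvector has a zero entry.

2. Fix an index $w$, condition on $(V_x)_{x\neq w}$, and regard $t=\delta V_w$ as a complex variable. Then $\det(H-\lambda)=\mathfrak a(\lambda)+t\,\mathfrak b(\lambda)$, where $\mathfrak a,\mathfrak b$ have degrees $n,n-1$ and are coprime by Step 1. The eigenvalues are the preimages of $t$ under the rational map $\tau=-\mathfrak a/\mathfrak b$, which has degree $n$ and fixes $\infty$.

The entries $q_x(\lambda)$ of column $w$ of $\operatorname{adj}(H-\lambda)$ are nonzero polynomials of degree less than $n$. They do not depend on $t$, and at an eigenvalue they form an eigenvector.

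Let $E$ consist of the finite critical values of $\tau$ and the finite values of $\tau$ at the roots of the $q_x$. Then $|E|\le2n^2$. Outside an event of probability $2C_0n^2\varepsilon^\alpha$, the disc $D(\delta V_w,\delta\varepsilon)$ avoids $E$. In that case each eigenvalue extends to a branch $\lambda(t)$ of $\tau^{-1}$ on this disc. The branch is univalent and omits every root $\zeta$ of every $q_x$. Koebe's one-quarter theorem gives $|\lambda-\zeta|\ge\delta\varepsilon|\lambda'|/4$ at the centre, whence
$$G(x,w):=\frac{d}{dt}\log q_x(\lambda(t))\Big|_{t=\delta V_w}\quad\text{satisfies}\quad|G(x,w)|\le\frac{4n}{\delta\varepsilon}.$$
By a union bound over $w$, with the stated probability we have $\|G\|\le4n^2/(\delta\varepsilon)$ for every eigenvalue.

3. Fix an eigenpair and put $M=H-\lambda$ and $T=\operatorname{diag}(v)^{-1}M\operatorname{diag}(v)$. Differentiating $Mv=0$ in $t$ gives $Mv'=\lambda'v-v(w)e_w$, that is, $TG(\cdot,w)=\lambda'\mathbf 1-e_w$. Thus $TG+I$ has rank at most one, and $s_{n-1}(T)\|G\|\ge1$. Since $T$ is unitarily similar to $M^\phi$,
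$$s_{n-1}(M^\phi)\ge\frac{\delta\varepsilon}{4n^2}\ge n\eta. \tag{2.2}$$

4. Write $\operatorname{adj}M=vu^{\mathsf T}$. For every $\chi$ we have $s_n(M^\chi)=0$ and, by the Cauchy–Schwarz inequality,
$$\prod_{j<n}s_j(M^\chi)=\|\operatorname{adj}M^\chi\|=\|e^{-\chi}v\|_2\|e^\chi u\|_2\ge\sum_x|v(x)u(x)|\ge n^{-1/2}\prod_{j<n}s_j(M^\phi).$$
Clearly $\mathcal D_{\eta'}(M^\chi)\ge\log\eta'+\sum_{j<n}\log s_j(M^\chi)$. By (2.2), $\mathcal D_\eta(M^\phi)\le\log\eta+\sum_{j<n}\log s_j(M^\phi)+\frac12$. These three inequalities give (2.1). ∎

## 3. Structure of the proof of Theorem 1.4

For finite $B\subset\mathbb Z^d$, let $H_B$ be the matrix defined as $H$ with $B$ in place of $\Lambda$. Set
$$\Phi^\eta_B(\chi)=\mathcal D_\eta\big((H_B-z)^\chi\big),\qquad\overline\Phi{}^\eta_B(\chi)=\mathbf E\,\Phi^\eta_B(\chi).$$
The expectation is taken at fixed $z$ and $\chi$, so $\overline\Phi$ is a deterministic function of these arguments.

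By Theorem 2.1, $\phi=\log|v|$ minimizes $\Phi_\Lambda^\eta$ at $z=\lambda$ up to an error $\log n$. We show that this functional is convex and almost local. On a region of size $r\ge(\log N)^C$ it behaves like $\int R_z(\nabla\chi)$, up to a polynomially small error per site. No regularity of $\phi$ is known at this stage, so the lower bound has to hold for rough functions.

There is no boundary condition on $\chi$, so the limiting functional is minimized by $\mu\cdot x$ plus a constant. This determines $\phi$ on the scale $N$.

The error $\log n$ is so small that $\phi$ is also an almost minimizer on every region of polylogarithmic or larger size. Near $\mu$ the Ronkin function is approximately quadratic. Hence $\phi-\mu\cdot x$ is close to a solution of a constant coefficient Neumann problem, and such solutions are Lipschitz on convex domains. This carries the estimate from one scale to the next smaller one. At the polylogarithmic scale, a trivial bound converts the averaged estimate into a pointwise one.

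## 4. The regularized determinant

**Lemma 4.1.** *Let $\eta\le1/e$ and $L=\log(1/\eta)$. The function $\Phi_B=\Phi^\eta_B$ is invariant under adding constants to $\chi$, is $|B|/\eta$-Lipschitz in $z$, and has the following properties.*

*(a) It is convex, and $\Phi_B(\chi\vee\chi')+\Phi_B(\chi\wedge\chi')\le\Phi_B(\chi)+\Phi_B(\chi')$.*

*(b) If $\operatorname{osc}(\chi-\chi')\le K$, then $\Phi^\eta_B(\chi)\ge\Phi_B^{\eta e^{-K}}(\chi')$ and $|\Phi_B(\chi)-\Phi_B(\chi')|\le K|B|$.*

*(c) If $B'\subset B$, then $\Phi_{B'}(\chi)\le\Phi_B(\chi)+L|B\setminus B'|$.*

*(d) $\|\nabla\chi\|_B\le C\big(\Phi_B(\chi)+CL|B|\big)$.*

*(e) For a partition $B=\bigcup B_i$,*
$$\Big|\Phi_B(\chi)-\sum_i\Phi_{B_i}(\chi)\Big|\le C\sum\big(L+|\chi(x)-\chi(y)|\big),$$
*where the last sum runs over linked pairs lying in different parts.*

*Proof.* Let $M=H_B-z$. By the Cauchy–Binet formula,
$$e^{2\Phi_B(\chi)}=\sum_{\substack{X,Y\subset B\\|X|=|Y|}}\eta^{2|X|}\,\big|\det M[B\setminus X;B\setminus Y]\big|^2\exp\Big(2\sum_X\chi-2\sum_Y\chi\Big). \tag{4.1}$$
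This gives the invariance, convexity, (b) and (c).

We also have $\Phi_B(\chi)=\frac12\log\det\Sigma-\sum_B\chi$, where $\Sigma=\sum_xe^{2\chi(x)}\Sigma_x$ and $\Sigma_x=\eta^2e_xe_x^*+Me_xe_x^*M^*\ge0$. For $x\ne y$ the mixed second derivative is
$$-2e^{2\chi(x)+2\chi(y)}\operatorname{tr}(\Sigma^{-1}\Sigma_x\Sigma^{-1}\Sigma_y)\le0,$$
which completes (a).

For (d), fix $e=\pm e_j$ and a residue class modulo $(b+2)\mathbb Z^d$. Let $J$ be the set of $x\in B$ in this class with $x+e\in B$ and $\chi(x+e)>\chi(x)$. Then $M[J;J+e]=a_{-e}I$. Keeping only this term in (4.1) gives $\Phi_B(\chi)\ge\sum_J(\chi(x+e)-\chi(x))-CL|B|$. Now sum over $e$ and over the classes.

Finally, $e^{\Phi_B(\chi)}$ is the volume spanned by the rows of $[\eta I,M^\chi]$. Each row is at distance at least $\eta$ from the span of the others. Changing one entry of $M^\chi$ by $t$ therefore changes $\Phi_B$ by at most $\log(1+|t|/\eta)$. This proves (e) and the Lipschitz bound in $z$. ∎

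It matters below that the constant in the next lemma does not depend on $\eta$ or $\chi$.

**Lemma 4.2.** *For deterministic $z,\eta,\chi$, and $|B|\le m$, $0<t\le m$,*
$$\mathbf P\big(|\Phi^\eta_B(\chi)-\overline\Phi{}^\eta_B(\chi)|>t\big)\le2e^{-ct^2/m}.$$

*Proof.* Freeze all variables except $V_x$. By the volume interpretation, $\Phi_B^\eta(\chi)$ is either constant, or a constant plus
$$Y=\tfrac12\log\frac{|V_x-w|^2+s^2}{1+|w|^2+s^2}$$
for some $w\in\mathbb C$ and $s\ge0$. We have $e^{2Y}\le1+|V_x|^2$ and $e^{-2Y}\le2(1+|V_x|^2)(1+|V_x-w|^{-2})$. By Assumption 1.2, $\mathbf Ee^{c|Y|}\le C$ uniformly in $w$ and $s$. The increments of the Doob martingale thus have uniformly bounded conditional exponential moments, and Bernstein's inequality applies. ∎

We use the following standard form of the Remez inequality. If $q\neq0$ is a trigonometric polynomial with frequencies in $[-b,b]^d$, and $\|q\|$ is the largest modulus of a coefficient, then $\int(|q|/\|q\|)^{-c}d\xi\le C$. For $q=p(e^{\nu+i\xi})-z$, Assumption 1.1 gives $\|q\|\ge ce^{|\nu|_\infty}$. Hence
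$$\int|q|^{-c}d\xi\le C,\qquad|\nu|_\infty-C\le R_z(\nu)\le C(1+|\nu|). \tag{4.2}$$
By uniform integrability, $R_z(\nu)$ is jointly continuous in $z$, $\nu$ and the coefficients of $p$.

For a lattice cube $B$ of side $m>2b$, define the convex function $F^\eta_m(\nu)=m^{-d}\,\overline\Phi{}^\eta_B(\nu\cdot x)$.

**Lemma 4.3.** *For $\delta\le1$, $\eta\le\min(\delta,1/e)$ and all $\nu$,*
$$|F_m^\eta(\nu)-R_z(\nu)|\le C\delta^c+C\,\frac{\log(1/\eta)+|\nu|}{m}.$$

*Proof.* 1. Let $T$ be the convolution operator with symbol $q=p(e^{\nu+i\xi})-z$ on $B$, with quasi-periodic boundary conditions whose phases $\vartheta\in\mathbb T^d$ are uniform and independent of $V$. It is normal, with eigenvalues $q((\vartheta+2\pi k)/m)$. In particular $\mathbf E\log|\det T|=m^dR_z(\nu)$.

The matrices $T+\delta V$ and $(H_B-z)^{\nu\cdot x}$ differ in $O(m^{d-1})$ entries, each by at most $Ce^{C|\nu|}$. By the last paragraph of the proof of Lemma 4.1, it suffices to show that
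$$m^{-d}\,\mathbf E\,\mathcal D_\eta(T+\delta V)=R_z(\nu)+O(\delta^c).$$

2. Let $\delta\le s\le1$, and let $X$ be diagonal and independent of $\vartheta$, with $\mathbf E|X_{xx}|^2\le4s^2$. We have $(T+X)(T+X)^*\le(1+s)TT^*+(1+s^{-1})XX^*$. Concavity of $\log\det$ and (4.2) give
$$m^{-d}\,\mathbf E\,\mathcal D_\eta(T+X)\le\tfrac12\int\log\big((1+s)|q|^2+9s\big)d\xi\le R_z(\nu)+Cs^c. \tag{4.3}$$
The choice $X=\delta V$, $s=\delta$ is the required upper bound.

3. Let $U$ be an independent diagonal matrix with i.i.d. entries uniform on the unit disc, and put
$$f(s)=m^{-d}\,\mathbf E\log|\det(T+\delta V+sU)|.$$
As a function of complex $s$ this is subharmonic and radial, so it is convex in $\log s$. By (4.3), $f(\delta^{1/4})\le R_z(\nu)+C\delta^c$.

The determinant is affine in each diagonal entry, so we can compare one site at a time. The function $w\mapsto\mathbf E\log|w+sU_x|$ is $1/s$-Lipschitz and dominates $\log|w|$. Hence $\mathbf E\log|w+\delta V_x+sU_x|\ge\log|w|-\delta/s$, and therefore $f(\delta^{1/2})\ge R_z(\nu)-\delta^{1/2}$. In the same way,
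$$f(\delta^2)-f(0)\le\sup_w\mathbf E\log\big(1+\delta/|V_x-w|\big)\le C\delta^{\alpha/2}.$$
Convexity gives $f(\delta^{1/2})-f(\delta^2)\le6\big(f(\delta^{1/4})-f(\delta^{1/2})\big)\le C\delta^c$. Altogether $f(0)\ge R_z(\nu)-C\delta^c$. Since $\mathcal D_\eta\ge\log|\det|$, this is the lower bound. ∎

## 5. Coarse graining

From now on $N^{-\gamma}\le\delta\le1$. Fix $\varepsilon=N^{-C}$ such that $2C_0n^3\varepsilon^\alpha\le N^{-3}$, and put
$$\eta=\frac{N^{-\gamma}\varepsilon}{4n^3},\quad L=\log\frac1\eta\asymp\log N,\quad\kappa=\frac1{100(d+2)},\quad r_*=\lceil L^{2/\kappa}\rceil,\quad\bar r=\lceil2N\operatorname{diam}\Omega\rceil .$$
We write $\Phi$ for $\Phi^\eta$.

### 5.1. Geometry and smoothing

For each $x\in\Lambda$ choose $\hat x\in N\Omega$ with $\lfloor\hat x\rfloor=x$. Let
$$\mathcal O_r=\mathcal O_r(x)=N\Omega\cap D(\hat x,r),\qquad Q_r=Q_r(x)=[\mathcal O_r].$$
For $r_*\le r\le\bar r$, the convex set $\mathcal O_r$ contains a ball $D(o,c_0r)$, where $c_0$ depends only on $\Omega$.

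By following a generic segment in $\mathcal O_r$, any two sites $y,y'\in Q_r$ can be joined within $Q_r$ by a nearest neighbour path of length $|y-y'|_1$. By moving towards $o$, one sees that each site of $Q_r$ is within bounded distance of a unit cell contained in $\mathcal O_r$. Consequently
$$\|\chi\|_{\ell^q(Q_r)}\le C\|\chi\|_{L^q(\mathcal O_r)}+C\|\nabla\chi\|_{Q_r},\qquad q\ge1. \tag{5.1}$$
The total variation of $\chi$ in $\mathcal O_r$ is at most $\|\nabla\chi\|_{Q_r}$. So the Poincaré and Sobolev inequalities for convex sets pass to $Q_r$. We also use that, for $t\le r$, the $t$-neighbourhood of the boundary of a convex set of diameter $O(r)$ has volume $O(tr^{d-1})$.

Let $\rho$ be a fixed smooth probability density, rescaled to be supported in $D(o,c_0r/2)$. For $r^{-1/2}\le h\le1/2$ define
$$S_h\chi(u)=\int\chi\big((1-h)u+hw\big)\rho(w)\,dw .$$
For $u$ within $c_0hr/2$ of $\mathcal O_r$, this involves only values of $\chi$ in $\mathcal O_r$. We have, for $j=1,2$,
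$$|\nabla^jS_h\chi|\le C(hr)^{1-j-d}\|\nabla\chi\|_{Q_r},\qquad\int_{\mathcal O_r}|\nabla S_h\chi|\le C\|\nabla\chi\|_{Q_r},\qquad\sum_{Q_r}|\chi-S_h\chi|\le Chr\|\nabla\chi\|_{Q_r}. \tag{5.2}$$
The first bound follows by differentiating. It holds with only the variation of $\chi$ within distance $Chr$ of the point, which gives the second bound. For the third, integrate along the maps $u\mapsto(1-t)u+tw$, $0\le t\le h$. They send $\mathcal O_r$ into itself and have Jacobian at least $2^{-d}$. This bounds $\int_{\mathcal O_r}|\chi-S_h\chi|$, and (5.1) converts the integral to a sum.

### 5.2. Upper and lower bounds

For an integer $r\in[r_*,\bar r]$ put
$$h=r^{-8\kappa},\qquad K=r^{4\kappa},\qquad m=\lfloor r^{1/3}\rfloor,\qquad\eta_r=\eta e^{-2K},\qquad S=S_h .$$
A function $\chi$ on $Q_r$ is *tame* if $\|\nabla\chi\|_{Q_r}\le r^{d+\kappa}$. A function $\psi$ is *slow* if it is $C^2$ on the $\sqrt d$-neighbourhood of $\mathcal O_r$, with $|\nabla\psi|+r|\nabla^2\psi|\le r^{1/6}$. By (5.2),
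$$|\nabla S\chi|+r|\nabla^2S\chi|\le r^{1/12}\qquad\text{for tame }\chi. \tag{5.3}$$
For $\eta'\in[\eta_r,\eta]$ we have $\log(1/\eta')\le3K\le r^{1/6}$, and Lemma 4.3 gives
$$|F_m^{\eta'}(\nu)-R_z(\nu)|\le C\big(\delta^c+r^{-1/6}+r^{-1/3}|\nu|\big). \tag{5.4}$$
Being convex with linear growth, $F_m^{\eta'}$ and $R_z$ are $C$-Lipschitz.

**Proposition 5.1.** *With probability at least $1-N^{-3}$, the following hold for all $x\in\Lambda$, all $|z|\le A$, and all integers $r\in[r_*,\bar r]$ and $s\in[r/2,r]$:*
$$\Phi_{Q_s}^{\eta'}(\psi)\le\int_{\mathcal O_s}F_m^{\eta'}(\nabla\psi)+Cr^{d-\kappa}\qquad\text{for slow }\psi\text{ and }\eta'\in\{\eta,\eta_r\}, \tag{5.5}$$
$$\Phi_{Q_s}(\chi)\ge\int_{\mathcal O_{s-hr}}F_m^{\eta_r}(\nabla S\chi)-Cr^{d-\kappa}\qquad\text{for tame }\chi. \tag{5.6}$$

*Proof.* 1. Let $\mathcal O$ be open and convex of diameter at most $2r$, and let $\mathcal O\cap\mathbb Z^d\subset B\subset[\mathcal O]$. Suppose that $\psi$ satisfies the derivative bounds of a slow function near $\mathcal O$. We claim that for $\eta'\in[\eta_r,\eta]$,
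$$\Big|\overline\Phi{}_B^{\eta'}(\psi)-\int_{\mathcal O}F_m^{\eta'}(\nabla\psi)\Big|\le Cr^{d-1/6}. \tag{5.7}$$
Partition $B$ into the cubes of a grid of side $m$ that lie in $\mathcal O$, and $O(mr^{d-1})$ singletons. By Lemma 4.1(e) this costs $O(r^dm^{-1}r^{1/6})$. Each singleton contributes $O(r^{1/6})$. On each cube, $\psi$ is within $Cm^2r^{-5/6}\le Cr^{-1/6}$ of its affine approximation, and we apply Lemma 4.1(b). The resulting Riemann sum approximates the integral with the stated error, because $F_m^{\eta'}$ is Lipschitz.

2. We next obtain concentration uniformly over two classes of functions, counted modulo constants.

Slow functions are within $Cr^{-1/6}$ of a family of $\exp(Cr^{2d/3}\log r)$ functions that are affine on each grid cube. A tame function with values in $K\mathbb Z$ is determined by at most $r^{d-3\kappa}$ signed jumps of size $K$ across edges. There are at most $\exp(Cr^{d-3\kappa}\log r)$ such functions.

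Take also a net of mesh $\eta_r/r$ in $z$, which has at most $e^{CK}$ points. By Lemma 4.2, each deviation of size $r^{d-\kappa}$ has probability at most $2\exp(-cr^{d-2\kappa})$. We take a union bound over these families and over $x,r,s$, and use the continuity bounds of Lemma 4.1. With probability at least $1-N^{-3}$,
$$|\Phi_{Q_s}^{\eta'}-\overline\Phi{}_{Q_s}^{\eta'}|\le Cr^{d-\kappa} \tag{5.8}$$
on both classes, for all $|z|\le A$ and $\eta'\in\{\eta,\eta e^{-K},\eta_r\}$. Together with (5.7), this proves (5.5).

3. Let $\chi$ be tame, and put $\chi_t=K\lfloor\chi/K+t\rfloor$. The average of $\|\nabla\chi_t\|_{Q_r}$ over $t\in[0,1]$ equals $\|\nabla\chi\|_{Q_r}$, so some $\chi_t$ is tame. Since $\operatorname{osc}(\chi-\chi_t)\le K$, Lemma 4.1(b) and (5.8) give
$$\Phi_{Q_s}^\eta(\chi)\ge\Phi_{Q_s}^{\eta e^{-K}}(\chi_t)\ge\overline\Phi{}_{Q_s}^{\eta e^{-K}}(\chi_t)-Cr^{d-\kappa}\ge\overline\Phi{}_{Q_s}^{\eta_r}(\chi)-Cr^{d-\kappa}.$$

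4. The functional $\overline\Phi$ is convex and translation invariant, so it can be averaged over translates. Put $\mathcal O'=(1-h)\mathcal O_{s-hr}$, $B=\mathcal O'\cap\mathbb Z^d$, and $\chi_*(u)=S\chi(u/(1-h))$. For $w\in\operatorname{supp}\rho$ we have $\mathcal O'+hw\subset\mathcal O_s$, and hence $B+\lfloor hw\rfloor\subset Q_s$. Moreover $|Q_s|-|B|\le Chr^d$, and
$$\chi_*(y)=\int\chi(y+\lfloor hw\rfloor)\rho(w)\,dw\qquad(y\in B).$$
Lemma 4.1(c) and Jensen's inequality yield
$$\overline\Phi{}_{Q_s}^{\eta_r}(\chi)\ge\overline\Phi{}_B^{\eta_r}(\chi_*)-CKhr^d .$$
By (5.3), the estimate (5.7) applies to $\chi_*$. After a change of variables, $\int_{\mathcal O'}F_m^{\eta_r}(\nabla\chi_*)$ differs from the integral in (5.6) by at most $Ch\int_{\mathcal O_r}(1+|\nabla S\chi|)\le Chr^{d+\kappa}$. All the errors are $O(r^{d-\kappa})$. ∎

Let $\mathcal G$ be the event on which Theorem 2.1 and Proposition 5.1 hold and $\max_\Lambda|V_x|\le1/\eta$. Theorem 2.1 applies because $P_N$ is irreducible, by Assumption 1.1 and the connectedness of $\Lambda$. We have $\mathbf P(\mathcal G)\ge1-N^{-2}$. On $\mathcal G$, cutting into singletons gives
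$$\Phi_B(\psi)\le CL|B|\qquad\text{for }B\subset\Lambda\text{ and $C$-Lipschitz }\psi. \tag{5.9}$$

In Sections 6 and 8 we work on $\mathcal G$, fix an eigenpair $(\lambda,v)$, and set $z=\lambda$ and $\phi=\log|v|$. The arguments there are deterministic.

## 6. Proof of Theorem 1.5

1. Take $r=s=\bar r$, so that $\mathcal O_{s-hr}=N\Omega$, and write $F=F_m^{\eta_r}$. By (2.1) with $\chi=0$, (5.9) and Lemma 4.1(d), we have $\|\nabla\phi\|_\Lambda\le CLn$. So $\phi$ is tame.

By (4.2) and (5.4), $F(\nu)\ge c|\nu|-C$, and $F$ has a minimizer $\nu_0$ with $|\nu_0|\le C$. Apply (2.1) with $\eta'=\eta_r$ and $\chi=\nu_0\cdot x$. Using (5.6) on the left and (5.5) on the right, we obtain
$$\int_{N\Omega}\big(F(\nabla S\phi)-\min F\big)\le CN^{d-\kappa}. \tag{6.1}$$

2. Let $h'=N^{-\kappa/(2d)}$ and $\psi=S_{h'}S\phi$. At each point, $\nabla\psi/(1-h')$ is an average of $\nabla S\phi$ against a probability density bounded by $C(h'N)^{-d}$. Jensen's inequality and (6.1) give
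$$F\big(\nabla\psi/(1-h')\big)\le\min F+CN^{-\kappa/2}.$$
Thus $|\nabla\psi|\le C$. By (5.4) and $N^{-1}\le\delta^{1/\gamma}$, we have $\nabla\psi\in\mathcal K_\lambda(C\delta^c)$ on a convex set containing $\Lambda$. As in (5.2),
$$\sum_\Lambda|\phi-\psi|\le CLh'N^{d+1}. \tag{6.2}$$
It remains to prove that $\max|\phi-\psi|\le N^{1-c}/2$, since (1.2) then follows by integrating $\nabla\psi$ along a segment.

3. Put $u_t=(\phi-\psi-t)_+$ and $\mathcal A_t=\{u_t>0\}$, and suppose that $\mathcal A_t$ is nonempty. By Lemma 4.1(a) and (2.1),
$$\Phi_\Lambda(\psi+u_t)-\Phi_\Lambda(\psi)\le\Phi_\Lambda(\phi)-\Phi_\Lambda\big(\phi\wedge(\psi+t)\big)\le\log n .$$
Let $B$ consist of $\mathcal A_t$ and the sites of $\Lambda$ linked to it. Then $u_t$ vanishes at both ends of each linked pair that joins $B$ to $\Lambda\setminus B$. Apply Lemma 4.1(e) to both terms on the left. The contributions of $\Lambda\setminus B$ cancel, and (5.9) gives $\Phi_B(\psi+u_t)\le CL|\mathcal A_t|$. By Lemma 4.1(d),
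$$\|\nabla u_t\|_\Lambda\le CL|\mathcal A_t| .$$

By (6.2), $|\mathcal A_t|\le n/4$ for $t\ge t_0:=CLh'N$. For such $t$, the Hölder and Sobolev inequalities give
$$I(t):=\sum_\Lambda u_t\le C|\mathcal A_t|^{1/d}\|\nabla u_t\|_\Lambda\le CL|\mathcal A_t|^{1+1/d}.$$
Since $I'(t)=-|\mathcal A_t|$ almost everywhere, $I$ vanishes for
$$t\ge t_0+CL\,I(t_0)^{1/(d+1)}.$$
By (6.2) this threshold is at most $N^{1-c}/2$, which bounds $\phi-\psi$ from above. Exchanging $\vee$ and $\wedge$ gives the lower bound. ∎

## 7. A decay estimate for almost minimizers

Let $\omega(t)=\sqrt{1+t^2}-1$. This function is convex, $1$-Lipschitz, and comparable to $\min(t^2,|t|)$. It satisfies $\omega(at)\le\max(a,a^2)\,\omega(t)$ for $a\ge0$.

For $z$ in the compact set $\mathcal Z$ of regular points, put $W(\nu)=R_z(\mu(z)+\nu)-R_z(\mu(z))$ and $\mathsf a=\nabla^2W(0)$. Uniformly in $z\in\mathcal Z$, for all $\nu$ and all $|\nu'|\le1$,
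$$c\,\omega(|\nu|)\le W(\nu)\le C\omega(|\nu|),\qquad|W(\nu+\nu')-W(\nu)-\mathsf a\nu\cdot\nu'|\le C|\nu'|\big(\omega(|\nu|)+|\nu'|\big). \tag{7.1}$$
For small $\nu,\nu'$ this is Taylor's formula. Otherwise it follows from the convexity and the Lipschitz continuity of $W$.

We need one result from elliptic theory, the scalar harmonic case of the main theorem of [BL].

> Let $\mathcal V$ be a bounded convex domain and $u_0\in\partial\mathcal V$. Suppose that $G\in H^1(\mathcal V)$ satisfies $\int_{\mathcal V}\nabla G\cdot\nabla\zeta=0$ for all $\zeta\in C_c^\infty(D(u_0,4t))$. Then
> $$\sup_{\mathcal V\cap D(u_0,t)}|\nabla G|^2\le Ct^{-d}\int_{\mathcal V\cap D(u_0,4t)}|\nabla G|^2,$$
> where $C$ depends only on $d$ and an upper bound for $t^d/|\mathcal V\cap D(u_0,t)|$.

**Lemma 7.1.** *There is $C_*$ such that for every $\theta\in(0,1/16]$ there is $\varepsilon_\theta>0$ with the following property. Let $z\in\mathcal Z$. Let $\mathcal U\subset D(0,1)$ be open and convex, containing $0$ and some ball of radius $c_0$, and write $\mathcal U_t=\mathcal U\cap D(0,t)$. Suppose that $g\in C^1(\overline{\mathcal U})$ and $0<\sigma\le\varepsilon_\theta$ satisfy $\int_{\mathcal U}\omega(g)\le\sigma^2$ and*
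$$\int_{\mathcal U}W(\nabla g)\le\int_{\mathcal U}W\big(\nabla(g-\zeta g+\zeta')\big)+\varepsilon_\theta\sigma^2 \tag{7.2}$$
*for all $\zeta,\zeta'\in C_c^2(D(0,1/2))$ of $C^2$ norm at most $1/\varepsilon_\theta$. Then*
$$\inf_{\ell\in\mathbb R}\ \theta^{-d}\int_{\mathcal U_\theta}\omega\Big(\frac{g-\ell}{\theta}\Big)\le C_*\sigma^2 .$$

*Proof.* 1. In (7.2) take $\zeta'=0$ and $\zeta=\zeta_0^2$, where $0\le\zeta_0\le1$ is a fixed cutoff equal to one on $D(0,1/4)$. Where $\zeta_0>0$, convexity gives
$$W\big(\nabla(g-\zeta_0^2g)\big)\le(1-\zeta_0^2)W(\nabla g)+\zeta_0^2\,W(-2g\nabla\zeta_0/\zeta_0)\le(1-\zeta_0^2)W(\nabla g)+C\omega(g).$$
The outer inequality is trivial where $\zeta_0=0$. Therefore
$$\int_{\mathcal U_{1/4}}\omega(|\nabla g|)\le C\sigma^2. \tag{7.3}$$

2. Fix $\theta$, and suppose that the conclusion fails along a sequence $(z_k,\mathcal U^k,g_k,\sigma_k)$ for which the hypotheses hold with $\varepsilon_\theta$ replaced by $\varepsilon_k\to0$. After passing to a subsequence, $\mathsf a_k\to\mathsf a$, and $\mathcal V_k=\mathcal U^k_{1/4}$ converges in the Hausdorff distance to an open convex set $\mathcal V$. This set contains a ball of radius $c_0/4$, and $0\in\overline{\mathcal V}$.

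The functions $g_k/\sigma_k$ are bounded in $L^1(\mathcal V_k)$. Split $\nabla g_k/\sigma_k$ according to whether $|\nabla g_k|\le1$. By (7.3), one part is bounded by $C$ in $L^2(\mathcal V_k)$ and the other is $O(\sigma_k)$ in $L^1(\mathcal V_k)$. Along a further subsequence, $g_k/\sigma_k\to G$ in $L^1_{\rm loc}(\mathcal V)$ with $\|\nabla G\|_{L^2(\mathcal V)}\le C$. Moreover $\mathbf 1_{\mathcal V_k}\nabla g_k/\sigma_k\to\mathbf 1_{\mathcal V}\nabla G$ when tested against bounded functions.

3. Take $\zeta=0$ and $\zeta'=t\sigma_k\zeta_1$ in (7.2), with $\zeta_1\in C_c^2(D(0,1/4))$. Use (7.1), divide by $\sigma_k^2$, and let $k\to\infty$. This gives
$$0\le t\int_{\mathcal V}\mathsf a\nabla G\cdot\nabla\zeta_1+C_{\zeta_1}t^2\qquad\text{for all real }t,$$
so the integral vanishes. A linear change of variables reduces $\mathsf a$ to the identity. The quoted theorem and the interior estimates for harmonic functions then give $|\nabla G|\le C_1$ on $\mathcal V\cap D(0,1/8)$. The constant $C_1$ does not depend on $\theta$. In particular $G(0)$ is defined by continuity.

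4. Define $S_h$ as in Section 5.1, now with a fixed $\rho$ compactly supported in $\mathcal V$ and with $0<h\le\theta$. Integration along segments, Jensen's inequality and (7.3) give
$$\int_{\mathcal V_k}\omega(g_k-S_hg_k)\le Ch\int_{\mathcal V_k}\omega(|\nabla g_k|)\le Ch\sigma_k^2 .$$
For fixed $h$ and large $k$, the points $(1-h)u+hw$ with $u\in\mathcal V_k$ and $w\in\operatorname{supp}\rho$ stay in a compact subset of $\mathcal V$. So $S_hg_k/\sigma_k-S_hG\to0$ uniformly on $\mathcal V_k$. Also $|S_hG-G(0)|\le2C_1\theta$ on $\mathcal U^k_\theta$. Using $\omega(s+t)\le2\omega(s)+t^2$, we obtain
$$\limsup_k\ \sigma_k^{-2}\theta^{-d}\int_{\mathcal U^k_\theta}\omega\Big(\frac{g_k-\sigma_kG(0)}{\theta}\Big)\le Ch\,\theta^{-d-2}+4C_1^2|D(0,1)| .$$
Letting $h\to0$ gives a contradiction for $C_*=4C_1^2|D(0,1)|+1$. ∎

## 8. Proofs of Theorem 1.4 and Corollary 1.6

### 8.1. Proof of Theorem 1.4

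Let $\mu=\mu(\lambda)$ and $f(y)=\phi(y)-\mu\cdot y$. Since $\delta=N^{-\gamma}$, (5.4) provides $\beta\in(0,\kappa/3]$ such that $|F_m^{\eta'}-R_\lambda|\le Cr^{-3\beta}$ on $\{|\nu|\le r^{1/6}\}$. Hence (5.5) and (5.6) hold with $R_\lambda$ as the integrand and with error $Cr^{d-3\beta}$.

Define
$$\mathcal E(x,r)=\min_{\ell\in\mathbb R}\ r^{-d}\sum_{y\in Q_r(x)}\omega\Big(\frac{f(y)-\ell}{r}\Big).$$
Fix an integer $M\ge16$ with $M^\beta\ge2^{d+4}C_*$, and put $\theta=1/M$. We prove by downward induction on $r$ that
$$\mathcal E(x,r)\le r^{-\beta}\qquad\text{for all }x\in\Lambda\text{ and all integers }r\in[r_*,\bar r]. \tag{8.1}$$

1. *The largest scales.* By (6.1) and (7.1), the mean of $\omega(|\nabla S\phi-\mu|)$ over $N\Omega$ is $O(N^{-3\beta})$. By Jensen's inequality, the mean of $|\nabla S\phi-\mu|$ is $O(N^{-3\beta/2})$. The Poincaré inequality, (5.1) and (5.2) give $\sum_\Lambda|f-\ell|\le CN^{d+1-3\beta/2}$ for some $\ell$. This proves (8.1) for $r\ge\bar r/(2M)$.

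For the induction step, let $r$ be a multiple of $M$ with $r/M\ge r_*$ and $2r\le\bar r$. We assume (8.1) at scale $2r$ and prove it at scale $r/M$.

2. *Local minimality.* Let $\psi$ be any function on $Q_s$. Apply (2.1) with the function equal to $\psi$ on $Q_s$ and to $\phi$ elsewhere, and cut along $Q_s$ by Lemma 4.1(e). This gives
$$\Phi_{Q_s}(\phi)\le\Phi_{Q_s}(\psi)+L+C\,\Gamma_s,\qquad\Gamma_s=\sum\big(L+|\phi(y)-\phi(y')|+|\phi(y)-\psi(y)|\big). \tag{8.2}$$
The sum runs over linked pairs $y\in Q_s$, $y'\in\Lambda\setminus Q_s$. Both sites are within $O(1)$ of the sphere of radius $s$ about $\hat x$. So each pair occurs for only $O(1)$ integers $s$.

By the induction hypothesis, $\sum_{Q_{2r}}|\phi-\ell_0|\le Cr^{d+1}$ for some constant $\ell_0$. Take $\psi=\ell_0$ and average over $s\in[r,3r/2]$. By (5.9), some $s$ satisfies $\Phi_{Q_s}(\phi)\le CLr^d$. Lemma 4.1(d) gives $\|\nabla\phi\|_{Q_r}\le CLr^d$. Thus $\phi$ is tame at scale $r$.

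3. *Rescaling.* Let $S$ be the smoothing at scale $r$, and let $\ell$ attain $\mathcal E(x,2r)$. On $\mathcal U=(\mathcal O_r-\hat x)/r$ put
$$g(u)=r^{-1}\big(S\phi(\hat x+ru)-\mu\cdot(\hat x+ru)-\ell\big).$$
By (5.2), $r^{-d-1}\sum_{Q_r}|\phi-S\phi|\le Cr^{-7\kappa}$. Together with (5.3) and the induction hypothesis, this gives $\|g\|_{C^2}\le Cr^{1/12}$. Since $\omega$ is Lipschitz, the normalized sums defining $\mathcal E$ at scales $r$ and $\theta r$ differ from the corresponding integrals for $g$ by $O_\theta(r^{-\kappa})$. Therefore
$$\int_{\mathcal U}\omega(g)\le\sigma^2:=2^{d+3}r^{-\beta},\qquad\mathcal E(x,\theta r)\le\inf_{\ell'}\theta^{-d}\int_{\mathcal U_\theta}\omega\Big(\frac{g-\ell'}\theta\Big)+O_\theta(r^{-\kappa}). \tag{8.3}$$

4. *Verification of (7.2).* Let $\zeta,\zeta'$ be as in Lemma 7.1. Define $\psi$ from $g-\zeta g+\zeta'$ by undoing the rescaling of Step 3. Since $\|g\|_{C^2}\le Cr^{1/12}$, the function $\psi$ is slow for large $N$. It equals $S\phi$ outside $D(\hat x,r/2)$. For integers $s\in[0.6r,0.9r]$, the estimates (5.5), (5.6) and (8.2) give
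$$\int_{\mathcal O_r}\big(R_\lambda(\nabla S\phi)-R_\lambda(\nabla\psi)\big)\le Cr^{d-3\beta}+C\,\Gamma_s+C\int_{\mathcal O_s\setminus\mathcal O_{s-hr}}(1+|\nabla S\phi|).$$
By (5.2) and tameness, the average over $s$ of each of the last two terms is at most $Chr^{d+\kappa}\le Cr^{d-3\beta}$. After rescaling, this is (7.2) with error $Cr^{-3\beta}$. For large $N$ the error is at most $\varepsilon_\theta\sigma^2$, and $\sigma\le\varepsilon_\theta$, because $r\ge r_*\to\infty$.

Lemma 7.1 and (8.3) now yield
$$\mathcal E(x,r/M)\le2^{d+3}C_*r^{-\beta}+O_\theta(r^{-\kappa})\le(r/M)^{-\beta}.$$
This proves (8.1).

5. *The pointwise bound.* By (8.1) and Jensen's inequality, for each integer $r\ge r_*$ there is $\ell(x,r)$ such that the mean of $|f-\ell(x,r)|$ over $Q_r(x)$ is at most $Cr^{1-\beta/2}$. For $r>\bar r$ this holds because $Q_r(x)=\Lambda$.

Bounding one term by the whole sum gives $|f(x)-\ell(x,r_*)|\le Cr_*^{d+1}$. Whenever $Q_r(y)\subset Q_{2r}(x)$, comparing the two means gives
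$$|\ell(y,r)-\ell(x,2r)|\le Cr^{1-\beta/2}.$$
Apply this at $x$ and at $y$ along the scales $r=2^jr_*$, up to the first $r\ge|\hat x-\hat y|$, and then once more to pass from $y$ to $x$. We obtain
$$|f(x)-f(y)|\le C|x-y|^{1-\beta/2}+Cr_*^{d+1}.$$
Since $r_*\le(\log N)^C$, this is (1.1). ∎

### 8.2. Proof of Corollary 1.6

(i) By continuity, $R_z(0)-\min R_z\ge c$ on $\mathcal Z$. Since $R_z$ is Lipschitz, for small $\delta_0$ the bounded convex set $\mathcal K_\lambda(C\delta^c)$ is at distance at least $c$ from the origin. So there is a unit vector $e$ with $\nu\cdot e\ge c$ on this set.

Let $t=\operatorname{dist}(x,\partial(N\Omega))$. If $x\notin N\Omega$, then $t\le\sqrt d$ and there is nothing to prove. Otherwise apply (1.2) with $y=\lfloor x+te/2\rfloor\in\Lambda$, and use $|v(y)|\le1$.

(ii) Let $y\in\Lambda$ be within $O(1)$ of $Nu_*$. The hypothesis and the compactness of $\mathcal Z$ give $\mu(\lambda)\cdot(x-y)\le-c|x-y|+C$ on $\Lambda$. Now use (1.1) and $|v(y)|\le1$. ∎

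## 9. Regular points: proof of Proposition 1.7

1. Suppose that $0$ is a regular value of the map $q(\xi)=p(e^{\mu+i\xi})-z$ from $\mathbb T^d$ to $\mathbb C$. Using $q$ as two local coordinates near its zeros, one sees that $R$ is smooth near $(z,\mu)$, jointly with the coefficients of $p$. Applying $\Delta\log|w|=2\pi\delta_0(w)$ along complex lines and integrating over the torus gives
$$e\cdot\nabla^2R_z(\mu)e=2\pi\int|\partial_eq|^2\,\delta_0(q)\,d\xi,\qquad e\in\mathbb R^d .$$
So the Hessian is positive definite unless some direction $e$ is tangent to the zero set of $q$ at all of its points. For $d=2$, this cannot happen if $q$ has a zero.

For the second family of symbols, $R_z$ is even, so $\mu=0$ minimizes it for every $z$. For the first family take $\mu_j=\frac12\log|a_{e_j}/a_{-e_j}|$. After a shift of the angles,
$$q=a_0-z+2\sum_j\sqrt{a_{e_j}a_{-e_j}}\cos\xi_j .$$
Hence $R_z$ is symmetric about $\mu$ in each coordinate, and its Hessian at $\mu$ is diagonal. If the $j$-th diagonal entry vanished, the zero set would be invariant under translations in $\xi_j$. This is impossible when the zero set is nonempty.

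In both cases, then, every regular value of $\xi\mapsto p_0(e^{\mu+i\xi})$ that lies in its range is a regular point. This analytic map is a submersion outside a null set. By Sard's theorem, these values form an open set of full measure for the image $\mathfrak m_0$ of Haar measure.

2. To count the eigenvalues in this set we compute the logarithmic potential, whose limit is the one proposed in [WSW]. Fix $z$ and a site $y$, and put $G=(H-z)^{-1}$ and $\phi=\log|G(\cdot,y)|$. The shortest path expansion used in Section 2 shows that $\phi$ is almost surely finite.

As a function of $t=\delta V_w$, $G(x,y)$ is a ratio of two affine functions. Its logarithmic derivative is $-G(x,w)G(w,y)/G(x,y)$, which has modulus $|G^\phi(x,w)|$. So $\|G^\phi\|\le2n/(\delta\varepsilon)$ with probability at least $1-2C_0n^2\varepsilon^\alpha$. On this event,
$$\Phi_\Lambda(\phi)-1\le\log|\det(H-z)|\le\Phi_\Lambda(\chi)\qquad\text{for all }\chi .$$
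As in Section 6, $\phi$ is tame, and (5.4)–(5.6) give $n^{-1}\log|\det(H-z)|\to\min R_z$ in probability. Also $n^{-1}\|H\|_{\rm HS}^2$ is bounded in probability. These two facts imply that the empirical eigenvalue measure converges weakly in probability to $\mathfrak m_p=\frac1{2\pi}\Delta_z\min R_z$; see [Ba, Section 2].

3. By Step 1, $\mathfrak m_{p_0}=\mathfrak m_0$. By the continuity of $R$ in the coefficients, $\mathfrak m_p\to\mathfrak m_0$ weakly as $p\to p_0$. Choose an open set of $\mathfrak m_0$-measure greater than $1-\varepsilon$ whose closure $\mathcal Z$ is a compact subset of the open set from Step 1. For $p$ near $p_0$, its $\mathfrak m_p$-measure still exceeds $1-\varepsilon$. By the implicit function theorem, the points of $\mathcal Z$ remain regular. ∎
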